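\documentclass[11pt,leqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\M}{\mathcal M}
\newcommand{\K}{\mathcal K}
\newcommand{\cS}{\mathcal S}
\newcommand{\cI}{\mathcal I}
\newcommand{\cR}{\mathcal R}
\newcommand{\hZ}{\widehat Z}
\newcommand{\tPhi}{\widetilde\Phi}
\newcommand{\one}{\mathbf 1}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\renewcommand{\theenumi}{\roman{enumi}}

\title[The critical Neumann problem in arbitrary domains]
{Sign-changing solutions for the critical Neumann problem
in arbitrary smooth bounded domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

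\begin{abstract}
We study the equation $\Delta u-\mu u+|u|^{4/(N-2)}u=0$ under the
homogeneous Neumann condition. For every $N\ge3$, every smooth bounded
domain in $\R^N$ and every $\mu>0$, we obtain a sequence of sign-changing
solutions whose energies tend to infinity. No symmetry, curvature or
nondegeneracy assumption is made. For $N\ge5$ we also obtain positive
solutions of arbitrarily large energy, again in every domain and for
every $\mu>0$. The proof combines a finite-dimensional reduction that is
uniform in the number of bubbles with a linking argument in the space
of their configurations.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\Omega\subset\R^N$, $N\ge3$, be a smooth bounded domain, let
$\mu>0$, and put $p=\frac{N+2}{N-2}$. This paper is about the
multiplicity of solutions of
\begin{equation}\label{P}
\begin{cases}
\Delta u-\mu u+|u|^{p-1}u=0&\text{in }\Omega,\\
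\partial_\nu u=0&\text{on }\partial\Omega.
\end{cases}
\end{equation}
They are the critical points in $H^1(\Omega)$ of
\[
J(u)=\frac12\int_\Omega(|\nabla u|^2+\mu u^2)
-\frac1{p+1}\int_\Omega|u|^{p+1}.
\]

Much of the work on \eqref{P} goes back to a conjecture of Lin and Ni
\cite{LN}, according to which positive solutions are constant when $\mu$
is small. It holds in convex domains of $\R^3$ by the theorems of Zhu
\cite{Zhu} and Wei and Xu \cite{WX}. Druet, Robert and Wei \cite{DRW}
proved it for solutions of bounded energy when $N=3$ or $N\ge7$ and the
boundary has positive mean curvature. Counterexamples in general
domains, with $\mu\to0$, were given by Rey and Wei \cite{RW} for $N=5$
and by Wei, Xu and Yang \cite{WXY} for $N=4,6$.

For fixed $\mu>0$, the constructions of infinitely many solutions that
we know of rely on symmetry. Comte and Knaap \cite{CK} obtained such
families in balls by reflecting solutions defined on sectors. Wang, Wei
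and Yan found infinitely many positive solutions in certain symmetric
nonconvex domains \cite{WWY1} and, for $N\ge4$, in symmetric domains
that include balls \cite{WWY2}. Recently Wu \cite{Wu}, adapting a scheme
of Sun, Wei and Yang \cite{SWY}, constructed infinitely many nonradial
sign-changing solutions in the unit ball of $\R^3$ for every $\mu>0$.
Without symmetry, Cao and Yan \cite{CY} obtained infinitely many
solutions of related problems, in which $\mu<0$ or a superlinear term is
added, under conditions on the dimension and on the boundary.

We show that no condition on the domain or the dimension is needed. Let
$c_\mu$ be the least energy of a nontrivial solution of \eqref{P}, and
let $\beta=S^{N/2}/N$ be the energy of a standard bubble, where $S$ is
the Sobolev constant.

\begin{theorem}\label{main}
Let $N\ge3$, let $\Omega\subset\R^N$ be any smooth bounded domain, and
let $\mu>0$. Then \eqref{P} has a sequence of sign-changing solutions
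$u_n\in C^2(\overline\Omega)$ with $J(u_n)\to\infty$. More precisely,
there are integers $m_n\to\infty$ and a negative least-energy solution
$w$ such that
\[
0<J(u_n)-c_\mu-m_n\beta\to0,\qquad
u_n\to w\ \text{in }L^1(\Omega),\qquad
\sup_\Omega(w-u_n)_+\to0 .
\]
If $\Omega$ is a ball, the $u_n$ are nonradial.
\end{theorem}

The same argument also removes the symmetry assumptions from the results
of \cite{WWY1,WWY2} when $N\ge5$.

\begin{theorem}\label{pos}
Let $N\ge5$, let $\Omega\subset\R^N$ be any smooth bounded domain, and
let $\mu>0$. Then \eqref{P} has a sequence of positive solutions whose
energies tend to infinity.
\end{theorem}

Theorem~\ref{main} contains the multiplicity statement of \cite{Wu},
although it does not prescribe the dihedral symmetry obtained there.
Theorem~\ref{pos} is false for $N=3$ by \cite{Zhu,WX}. We do not settle
the case $N=4$ of that theorem, and we do not treat $\mu\le0$.

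Several ingredients come from earlier work. Taking the number of bubbles
as the large parameter is an idea of Wei and Yan \cite{WY}. Placing many
bubbles on a solution of the opposite sign is the mechanism of del Pino,
Musso, Pacard and Pistoia \cite{DMPP}. That many interacting bubbles
lower the energy is the key estimate of Bahri and Coron \cite{BC}.
Reductions with an unbounded number of peaks appear, for subcritical
exponents, in \cite{LNW}, and pointwise control by a sum of bubbles is
the theme of \cite{DHR}. Analyticity was used to handle a degenerate
background solution in \cite{RV}. Our cycle of configurations is the
classical one from the mod~2 homology of braid groups \cite{Fuks}, and
our use of the Pohozaev identity follows \cite{DS}. What replaces
symmetry here is a reduction valid for arbitrary weakly interacting
configurations of any size, together with a linking between that cycle
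and the configurations that lie on a line.

Section~\ref{outline} sets up the construction, Section~\ref{red}
performs the reduction, and Section~\ref{proof} proves the theorems. The
estimates for the approximate solution and for the reduced energy are in
Appendices~\ref{appA} and~\ref{appB}.

\section{Outline of the proof}\label{outline}

We use the notation
\[
\gamma=\tfrac{N-2}2,\qquad s=\min\{\gamma,2\},\qquad
r=\tfrac N{N-1},\qquad f(t)=|t|^{p-1}t .
\]
The scalar product of $H^1(\Omega)$ is
$\ip uv=\int_\Omega(\nabla u\cdot\nabla v+\mu uv)$, and $T$ is the
inverse of $-\Delta+\mu$ with the Neumann condition. Thus
$\nabla J(u)=u-Tf(u)$. The formula $\ip\phi{Tg}=\int_\Omega\phi g$ gives
a meaning to orthogonality when $\phi$ is only integrable.

Adimurthi and Mancini \cite{AM} and X.-J.~Wang \cite{Wang} proved that
the infimum of $J$ on $\{u\ne0:\ip{\nabla J(u)}u=0\}$ lies in
$(0,\beta/2)$, and that $J$ satisfies the Palais--Smale condition below
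$\beta/2$. Hence this infimum is $c_\mu$. By elliptic regularity and the
strong maximum principle, the set $\K$ of nonpositive minimizers is a
nonempty compact subset of $C^2(\overline\Omega)$, and its elements are
strictly negative. They may be degenerate, so we enlarge $\K$ to a
manifold.

\begin{lemma}[The background]\label{bg}
There are a finite-dimensional space $E$ spanned by Neumann
eigenfunctions and a finite-dimensional analytic manifold
$\M\subset C(\overline\Omega)$ of negative functions, containing $\K$,
with the following properties, where $E_w=\{e\in E:\ip ew=0\}$.
\begin{enumerate}
\item For $w\in\M$ we have $\nabla J(w)\in E_w$ and $J(w)\ge c_\mu$. The
sets $\M\cap\{J\le c_\mu+\eta\}$ are compact for small $\eta$ and shrink
to $\K$ as $\eta\to0$.
\item Let $w\in\K$. If $\phi\perp E_w$ and $\phi-T(f'(w)\phi)\in E_w$,
then $\phi=0$. The tangent space of $\M$ at $w$ projects isomorphically
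onto $E_w$.
\item There are $c,\vartheta>0$ with
$|\nabla_\M J|\ge c(J-c_\mu)^{1-\vartheta}$ near $\K$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $L_w\phi=\phi-T(f'(w)\phi)$. Let $E$ be spanned by so many of the
first eigenfunctions that $L_w$ is positive definite on $E^\perp$ for
all $w\in\K$. Since $E$ contains the constants,
$E_w^\perp=E^\perp\oplus\R w$. Suppose that $0\ne\phi\in E_w^\perp$ and
$L_w\phi\in E_w$. Then $\phi\notin E^\perp$, and $L_w$ is nonnegative on
$E^\perp\oplus\R\phi=E_w^\perp$. This contradicts $L_ww=(1-p)w$.

The map $(w,e)\mapsto(w-Tf(w)-e,\ip ew)$ is analytic for negative
$w\in C(\overline\Omega)$ and $e\in E$. At a point of $\K\times\{0\}$,
its derivative restricted to $E_w^\perp\times E$ is Fredholm of index
zero and, by the above, injective. Its zero set near $\K\times\{0\}$ is
therefore an analytic manifold with tangent spaces as in (ii). We let
$\M$ be a relatively compact neighborhood of $\K$ in it, noting that
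$e=\nabla J(w)$ is determined by $w$. On $\M$ we have
$\ip{\nabla J(w)}w=0$, so $J\ge c_\mu$ with equality exactly on $\K$.
This gives (i). Finally, (iii) is the gradient inequality of
{\L}ojasiewicz \cite{Loj} for the analytic function $J|_\M$.
\end{proof}

The bubbles are the solutions
\[
U_{x,\eps}(y)=[N(N-2)]^{\gamma/2}
\Big(\frac{\eps}{\eps^2+|y-x|^2}\Big)^{\gamma}
\]
of $-\Delta U=U^p$ in $\R^N$. We write $U=U_{0,1}$ and $B=\int U^p$;
recall that $\int U^{p+1}=N\beta$. A \emph{configuration} is a family
$\xi=((x_i,\eps_i))_{i=1}^k$ in $\Omega\times(0,\infty)$. We put
\begin{gather*}
U_i=U_{x_i,\eps_i},\qquad a_i=\eps_i^\gamma,\qquad
d_i=\operatorname{dist}(x_i,\partial\Omega),\qquad
D_i(y)=(\eps_i^2+|y-x_i|^2)^{1/2},\\
q_{ij}=\Big(\frac{\eps_i\eps_j}{\eps_i^2+\eps_j^2+|x_i-x_j|^2}\Big)^\gamma
\quad(i\ne j),\qquad q_{ii}=\Big(\frac{\eps_i}{d_i}\Big)^{2\gamma},\\
Q_i=\eps_i^s+\sum_{j=1}^kq_{ij},\qquad Q=\sum_{i=1}^kQ_i,\qquad
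A=\sum_{i=1}^k\eps_i^s .
\end{gather*}
A pair $(w,\xi)$ with $w\in\M$ is \emph{admissible} if $Q+J(w)-c_\mu$ is
at most a small constant depending only on $\Omega$ and $\mu$.
\emph{Constants $c,C$ never depend on $k$, unless a subscript says so,
and $o(1)$ denotes a quantity that tends to zero with $Q+J(w)-c_\mu$,
uniformly in $k$ and in all indices.} We write $X\asymp Y$ for
$cY\le X\le CY$.

Let $\partial_{i0}=\eps_i\partial/\partial\eps_i$ and
$\partial_{il}=\eps_i\partial/\partial x_{i,l}$ for $1\le l\le N$. Define
\[
P_i=T(U_i^p),\qquad Z_{il}=\partial_{il}U_i,\qquad
\hZ_{il}=\partial_{il}P_i=T(pU_i^{p-1}Z_{il}),\qquad
V=w+\sum_{i=1}^kP_i .
\]
The function $V$ is the approximate solution. The background is treated
as the component with index $0$. We fix $x_0\in\Omega$ and set
$\eps_0=1$, $U_0=U_{x_0,1}$ and $Q_0=Q$, so that $|w|\asymp U_0$ in
$\Omega$ and $q_{0j}\le a_j\le Q_j$. We also put $W_0=w$ and $W_i=U_i$
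for $i\ge1$. The norms we use are
\[
\|\phi\|_*=\sup_\Omega\frac{|\phi|}{\rho},\qquad
\|\phi\|_i=\Big(\int_{\R^N}\Big|\frac\phi{U_i}\Big|^rU_i^{p+1}\Big)^{1/r},
\qquad\text{where }\rho=\sum_{i=0}^kU_i,\quad\rho_i=\rho-U_i .
\]
Functions given on $\Omega$ are extended by zero. Finally, let
\[
\delta_k=\frac1{\log k}\quad(N=3),\qquad
\delta_k=k^{3-N}\quad(4\le N\le6),\qquad
\delta_k=k^{-\frac N{N-4}}\quad(N\ge7).
\]

\begin{theorem}\label{constr}
For every sufficiently large $k$ that is a power of $2$, there is an
admissible pair $(w,\xi)$ with $m$ bubbles, $1\le m\le k$, and a solution
$u=V+\phi$ of \eqref{P} such that
\[
0<J(u)-c_\mu-m\beta\le C\delta_k .
\]
Moreover $Q+J(w)-c_\mu\to0$ and $\|\phi\|_*\to0$ as $k\to\infty$.
\end{theorem}

Here is the idea. A positive bubble on the negative background costs an
energy of order $\eps_i^s$ in excess of $\beta$, while each interaction
lowers the energy by an amount of order $q_{ij}$. Very small bubbles that
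stay apart therefore have positive excess. If $k$ equal bubbles lie on a
line, their interactions keep the excess below $C\delta_k$. For $k=2^n$
these two families link, and a critical value lies between the two
bounds. Some bubbles may disappear in the min-max process, each taking
away the energy $\beta$, but the small positive excess survives.

\section{Finite-dimensional reduction}\label{red}

Throughout this section $(w,\xi)$ is admissible. Let $E_0=E_w$ and
$E_i=\operatorname{span}\{\hZ_{i0},\dots,\hZ_{iN}\}$ for $i\ge1$. For
$\zeta\in E_i$ put $|\zeta|=\sup_\Omega|\zeta|/U_i$. When $i\ge1$, this
is comparable to the largest coefficient of $\zeta$, by
Lemma~\ref{one}(i). We shall solve the projected problem
\begin{equation}\label{proj}
\nabla J(V+\phi)=\nabla J(w)+\sum_{i=0}^k\zeta_i,\qquad
\zeta_i\in E_i,\qquad\phi\perp E_i\quad(0\le i\le k).
\end{equation}
Its first equation can be written as
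\begin{equation}\label{proj2}
\phi=T\Big(f(V+\phi)-\sum_{i=0}^kf(W_i)\Big)+\sum_{i=0}^k\zeta_i .
\end{equation}

\subsection{The Linear Problem}
We begin with a single component.

\begin{lemma}\label{lin1}
Let $0\le i\le k$, $\phi\in C(\overline\Omega)$, $\phi\perp E_i$ and
$\zeta\in E_i$. Then
\[
\|\phi\|_i+|\zeta|\le C\|\phi-T(f'(W_i)\phi)-\zeta\|_i .
\]
\end{lemma}

\begin{proof}
For $i=0$ this follows from Lemma~\ref{bg}(ii), the compactness of $T$
on $L^r(\Omega)$, elliptic regularity and the compactness of $\K$.

For $i\ge1$, regard $\psi=\phi/U_i$ as an element of $L^r(\mathbb S^N)$,
as explained in Appendix~\ref{appA}. The operator
$\psi\mapsto U_i^{-1}\,\Gamma*(pU_i^p\psi)$ is a multiple of the inverse
of the conformal Laplacian. It is compact, and its fixed vectors are the
spherical harmonics of degree one, which are spanned by the $Z_{il}/U_i$.
The condition $\phi\perp E_i$ says that $\psi$ is orthogonal to them. So
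the estimate holds with $\Gamma*$ and $Z_{il}$ in place of $T$ and
$\hZ_{il}$.

By Lemma~\ref{one}(i), $\|\hZ_{il}-Z_{il}\|_i=o(1)$. On the sphere, the
difference between the kernels of $T$ and $\Gamma*$ is bounded by
$C|\hat x-\hat y|^{2-N}$ and tends to zero almost everywhere, by
\eqref{G1} and \eqref{G2}. Splitting off a small neighborhood of the
diagonal, we see that the corresponding operator has norm $o(1)$ on
$L^r(\mathbb S^N)$. The estimate persists under these perturbations.
\end{proof}

\begin{proposition}\label{lin}
For each $h\in C(\overline\Omega)$ the problem
\[
\phi-T(f'(V)\phi)=h+\sum_{i=0}^k\zeta_i,\qquad\zeta_i\in E_i,\qquad
\phi\perp E_i\quad(0\le i\le k)
\]
has a unique solution, and $\|\phi\|_*+\max_i|\zeta_i|\le C\|h\|_*$.
\end{proposition}

\begin{proof}
The problem is Fredholm of index zero, so it suffices to prove the
estimate. Let $M=\|\phi\|_*+\max_i|\zeta_i|$. For each $i$,
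\[
\phi-T(f'(W_i)\phi)-\zeta_i
=h+T\big((f'(V)-f'(W_i))\phi\big)+\sum_{j\ne i}\zeta_j .
\]
By \eqref{S2}, the first and last terms have $\|\cdot\|_i$ norms at most
$C\|h\|_*$ and $CQ_iM$. By \eqref{S1}, the norm of the middle term is at
most $CM\int_\Omega|f'(V)-f'(W_i)|\rho U_i$. The part of this integral
over $\{\rho_i>U_i\}$ is $O(Q_i)$ by \eqref{S4}. The remaining part is
$o(1)$, because $f'$ is locally H\"older continuous and
$\|V-W_i\|_i\le CQ_i$ by \eqref{VW}. Lemma~\ref{lin1} gives
\begin{equation}\label{loc0}
\max_i(\|\phi\|_i+|\zeta_i|)\le M':=C\|h\|_*+o(1)M .
\end{equation}

Next take the sets $\omega_i,\omega_*$ of Lemma~\ref{many}, with
$\tau=Q^{1/N}$. Then
\[
|T(f'(V)\phi)|\le o(1)M\rho
+C\sum_i\Gamma*(U_i^{p-1}|\phi|\one_{\omega_i}).
\]
On $\omega_i$ we have $|\phi|/U_i\le2M$, so the norm of
$\one_{\omega_i}\phi/U_i$ in $L^N(\mathbb S^N)$ is at most
$C\|\phi\|_i^{r/N}M^{1-r/N}$. The kernel $|\hat x-\hat y|^{2-N}$ lies in
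the dual space $L^r(\mathbb S^N)$. Hence the $i$th term of the sum is at
most $C(M')^{r/N}M^{1-r/N}U_i$. The equation for $\phi$ now yields
$M\le CM'+C(M')^{r/N}M^{1-r/N}$. Thus $M\le CM'$, and the estimate
follows from \eqref{loc0}.
\end{proof}

\subsection{The Nonlinear Problem}

\begin{proposition}\label{nonlin}
Problem \eqref{proj} has a unique solution with $\|\phi\|_*$ below a
fixed small constant. It is a $C^1$ function of $(w,\xi)$, it does not
depend on the labeling of the bubbles, and
\begin{equation}\label{loc}
\|\phi\|_*=o(1),\qquad\|\phi\|_i+|\zeta_i|\le CQ_i\quad(0\le i\le k).
\end{equation}
\end{proposition}

\begin{proof}
Let $\mathcal N(\phi)=f(V+\phi)-f(V)-f'(V)\phi$. Since
$T\rho^p\le C\rho$ by \eqref{S4}, we have, for
$\|\phi\|_*,\|\phi'\|_*\le1$,
\[
\|T(\mathcal N(\phi)-\mathcal N(\phi'))\|_*
\le C(\|\phi\|_*+\|\phi'\|_*)^{\min\{1,p-1\}}\|\phi-\phi'\|_* .
\]
Propositions~\ref{lin} and~\ref{err} and the contraction principle give
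existence, uniqueness and $\|\phi\|_*+\max_i|\zeta_i|=o(1)$. The implicit
function theorem in $C(\overline\Omega)$ gives the $C^1$ dependence. By
\eqref{proj2}, $\phi$ is then $C^1$ with values in $H^1(\Omega)$ as well.

For the local estimate, put $u=V+\phi$ and
\begin{equation}\label{Ri}
v_i=u-W_i,\qquad\cR_i=f(u)-f(W_i)-f'(W_i)v_i,\qquad
g_i=\sum_{j\ne i}f(W_j).
\end{equation}
Equation \eqref{proj2} becomes
\[
\phi-T(f'(W_i)\phi)-\zeta_i
=T\big(\cR_i-g_i+f'(W_i)(V-W_i)\big)+\sum_{j\ne i}\zeta_j .
\]
We have $|g_i|\le C\rho_i^p$ everywhere and $|\cR_i|\le C\rho_i^p$ on
$\{\rho_i>U_i\}$. On $\{\rho_i\le U_i\}$ we have
$|\cR_i|\le CU_i^p|v_i/U_i|^r$, since $r\le\min\{2,p\}$.
Lemma~\ref{lin1}, together with \eqref{S1}, \eqref{S2}, \eqref{S4} and
\eqref{VW}, gives $\|\phi\|_i+|\zeta_i|\le CQ_i+C\|\phi\|_i^r$. The last
term is absorbed because $\|\phi\|_i\le C\|\phi\|_*=o(1)$.
\end{proof}

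Write $u=u(w,\xi)=V+\phi$, with $u=w$ if $k=0$. The reduced energy is
\[
\Phi(w,\xi)=J(u(w,\xi))-c_\mu-k\beta .
\]

\begin{lemma}\label{der}
If $(w,\xi)$ is a critical point of $\Phi$, then $u$ solves \eqref{P}.
Moreover, for every admissible pair,
\begin{equation}\label{der0}
\partial_{i0}\Phi=\ip{\nabla J(u)}{\hZ_{i0}}+O(Q_i^2),\qquad
\nabla_w\Phi=\nabla_\M J(w)+O(Q).
\end{equation}
\end{lemma}

\begin{proof}
We have $\nabla J(u)=e+\sum_{i\ge1}\zeta_i$, where
$e=\nabla J(w)+\zeta_0\in E_w$. Write $\zeta_i=\sum_n\lambda_{in}\hZ_{in}$.
The projection of $\phi$ onto $E$ is $t$ times that of $w$ for some
$t\in\R$, and $|t|\le C\|\phi\|_0\le CQ$. Differentiating this relation
and the conditions $\ip\phi{\hZ_{jn}}=0$, we find
\begin{equation}\label{der1}
\begin{aligned}
\partial_{il}\Phi&=\Big\langle e+\sum_{j\ge1}\zeta_j,\hZ_{il}\Big\rangle
-\sum_n\lambda_{in}\int_\Omega\partial_{il}\partial_{in}(U_i^p)\,\phi,\\
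d_w\Phi[\dot w]&=(1+t)\ip e{\dot w}+\sum_{j\ge1}\ip{\zeta_j}{\dot w}.
\end{aligned}
\end{equation}
The integrals in the first line are $O(\|\phi\|_i)$, and
$|\ip{\zeta_j}{\dot w}|\le Ca_j|\zeta_j|\|\dot w\|_\infty$. With
\eqref{loc}, this gives \eqref{der0}.

By Lemma~\ref{one}(i), the matrix $(\ip{\hZ_{il}}{\hZ_{in}})_{l,n}$
converges to a positive diagonal matrix. Also
$|\ip{\zeta_j}{\hZ_{il}}|\le Cq_{ij}|\zeta_j|$ for $j\ne i$, and
$|\ip e{\hZ_{il}}|\le Ca_i|e|$. Put $\lambda=\max_{i\ge1}|\zeta_i|$. At a
critical point, the first line of \eqref{der1} gives
$\lambda=o(1)(\lambda+|e|)$. The second line and Lemma~\ref{bg}(ii) give
$|e|=o(1)\lambda$. Hence $\nabla J(u)=0$.
\end{proof}

The next lemma describes the disappearance of bubbles.

\begin{lemma}\label{remove}
Fix $k$ and $0\le m\le k$. Consider a sequence of admissible pairs with
$k$ bubbles such that $w$ and $(x_i,\eps_i)_{i\le m}$ converge to an
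admissible pair $(w',\xi')$, while $Q_i\to0$ for $i>m$. Then
$\Phi\to\Phi(w',\xi')$. The derivatives of $\Phi$ with respect to $w$ and
the first $m$ bubbles converge to those at $(w',\xi')$.
\end{lemma}

\begin{proof}
We argue along subsequences. The functions $f(u)$ are bounded in
$L^{(p+1)/p}$. By \eqref{proj2}, we may assume that $\phi\to\phi'$ in
$L^2$ and almost everywhere, and that $\zeta_i$ converges for $i\le m$.
For $i>m$ we have $|\zeta_i|\to0$ by \eqref{loc}, and $U_i,U_i^p\to0$ in
$L^1(\Omega)$. So $\phi'$ solves \eqref{proj} for $(w',\xi')$ and has
small $*$-norm. By uniqueness, it is the solution given by
Proposition~\ref{nonlin}. The derivatives converge by \eqref{der1}.

Write $\phi=\sum_i\phi U_i/\rho$. The terms with $i\le m$ are uniformly
bounded and converge in measure. For $i>m$,
\[
\int_\Omega|\phi U_i/\rho|^{p+1}\le\int_\Omega U_i^p|\phi|\le CQ_i\to0,
\qquad
\int_\Omega|P_i-U_i|^{p+1}\le C\|P_i-U_i\|_i^r\to0 .
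\]
Thus $u-\sum_{i>m}U_i\to u'=u(w',\xi')$ in $L^{p+1}(\Omega)$. Since
$q_{ij}\to0$ for $i>m$ and all $j$, it follows that
$\int_\Omega|u|^{p+1}\to\int_\Omega|u'|^{p+1}+(k-m)N\beta$. Also
$\ip{\nabla J(u)}u\to\ip{\nabla J(u')}{u'}$ by \eqref{proj}. Now use
$J(u)=\frac1N\int_\Omega|u|^{p+1}+\frac12\ip{\nabla J(u)}u$.
\end{proof}

\section{Proof of the Main Result}\label{proof}

We first record what Appendix~\ref{appB} proves about $\Phi$. There are
coefficients $b_i\asymp1$ and $I_{ij}=I_{ji}\asymp q_{ij}$, for
$1\le i,j\le k$, such that
\begin{equation}\label{E}
\Phi=J(w)-c_\mu+\cS-\cI+o(Q),\qquad
\cS=\sum_ib_i\eps_i^s,\qquad\cI=\frac12\sum_{i,j}I_{ij},
\end{equation}
and $|\partial_{i0}\Phi|\le CQ_i$. For $N\ge7$ all the $b_i$ equal the
same constant. For $L\ge1$, write $j\prec i$ if $\eps_j<\eps_i$ and
$|x_i-x_j|\le2L\eps_i$; thus the $j$th bubble sits in the core of the
$i$th. For every $\sigma\in(0,1)$ there is $L$ such that
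\begin{equation}\label{D}
\partial_{i0}\Phi\le(1+\sigma)s\,b_i\eps_i^s
-(1-\sigma)\gamma\sum_{j\not\prec i}I_{ij}
+(1+\sigma)\gamma\sum_{j\prec i}I_{ij},
\end{equation}
provided that $Q+J(w)-c_\mu$ is small in terms of $\sigma$. The first sum
includes $j=i$. In particular,
\begin{gather}
\Phi\le J(w)-c_\mu+CA-cQ,\label{E2}\\
Q_i\le C\Big(\eps_i^s+|\partial_{i0}\Phi|
+\sum_{j:\,\eps_j<\eps_i}Q_j\Big).\label{D2}
\end{gather}

\subsection{Two linked families}
Call a set of points \emph{aligned} if it lies on a line parallel to the
first coordinate vector $e_1$. The aligned sets form a submanifold of
dimension $k+N-1$ in the manifold of $k$-point subsets of $\R^N$.

\begin{lemma}\label{chain}
If $(w,\xi)$ is admissible, $w\in\K$, the $k$ centers are aligned and all
the $\eps_i$ equal $\eps$, then $\Phi\le C\delta_k$ for large $k$.
\end{lemma}

\begin{proof}
Let $t_1<\dots<t_k$ be the first coordinates of the centers. Since
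$q_{ij}$ is small, $q_{ij}\ge c(\eps/|t_i-t_j|)^{2\gamma}$. For
$1\le l\le k/2$ we have
$\sum_i(t_{i+l}-t_i)\le l\operatorname{diam}\Omega$, so Jensen's
inequality gives $\sum_i(t_{i+l}-t_i)^{-2\gamma}\ge ck(k/l)^{2\gamma}$.
Hence $Q\ge ck\Lambda_k\eps^{2\gamma}$, where $\Lambda_k=k\log k$ if
$N=3$ and $\Lambda_k=k^{N-2}$ if $N\ge4$. By \eqref{E2},
\[
\Phi\le k(C\eps^s-c\Lambda_k\eps^{2\gamma})
\le Ck\Lambda_k^{-s/(2\gamma-s)}=C\delta_k .\qedhere
\]
\end{proof}

\begin{lemma}\label{torus}
Let $k=2^n$. The manifold of $k$-point subsets of $\Omega$ contains a
compact submanifold $\mathcal T$, without boundary and of dimension
$(N-1)(k-1)$, which meets the aligned sets in exactly one point, and does
so transversally.
\end{lemma}

\begin{proof}
Let $\mathcal T_0=\{\{0\}\}$, and let $\mathcal T_n$ consist of the sets
\[
(\theta+\tfrac1{10}X)\cup(-\theta+\tfrac1{10}X'),\qquad
\theta\in\mathbb S^{N-1},\quad X,X'\in\mathcal T_{n-1}.
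\]
Each such set lies in $B(0,10/9)$ and has barycenter $0$. Its two halves
lie in $B(\pm\theta,1/9)$ and have barycenters $\pm\theta$. So it
determines $(\theta,X,X')$ smoothly, up to the free involution
$(\theta,X,X')\mapsto(-\theta,X',X)$. By induction, $\mathcal T_n$ is a
compact submanifold of dimension $(N-1)(2^n-1)$.

If the set is aligned, then $\theta=\pm e_1$ and $X,X'$ are aligned. By
induction there is exactly one such set. A variation of it that is
tangent to the aligned sets displaces all points equally in the
directions orthogonal to $e_1$. If it is also tangent to $\mathcal T_n$,
then comparing the barycenters of the halves gives $\dot\theta=0$, and
induction gives $\dot X=\dot X'=0$. The dimensions are complementary, so
the intersection is transversal. A dilation and a translation place
$\mathcal T_n$ in $\Omega$.
\end{proof}

\subsection{The min-max argument}
Let $k=2^n$ be large. To keep the scales small we penalize $A$. Set
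\[
\eta=\delta_k\log\log k,\qquad H(A)=\eta^{-3/2}(A-\eta)_+^2,\qquad
\tPhi=\Phi-H(A).
\]
Then $\eta\to0$ and $\delta_k/\eta\to0$ as $k\to\infty$. By \eqref{E2},
$\tPhi\le J(w)-c_\mu+C\eta-cQ$. We can therefore fix $K$, independent of
$k$, such that
\begin{equation}\label{wall}
\tPhi<0\qquad\text{if }J(w)\le c_\mu+\eta\text{ and }Q=K\eta .
\end{equation}

\begin{proposition}\label{minmax}
The function $\tPhi$ has a critical point with $m$ bubbles,
$1\le m\le k$, at which $J(w)\le c_\mu+\eta$, $Q\le K\eta$ and
$0<\tPhi\le C\delta_k$.
\end{proposition}

\begin{proof}
Let $\mathcal X$ be the set of pairs $(w,\xi)$ with $k$ unlabeled
bubbles, $J(w)<c_\mu+2\eta$ and $Q<2K\eta$. The $(x_i,\eps_i)$ are
distinct, so $\mathcal X$ is a manifold. We give it the sum of the metric
of $\M$ and $\sum_i\eps_i^{-2}(|dx_i|^2+d\eps_i^2)$. The subset
$\mathcal X_0=\{J(w)\le c_\mu+\eta,\ Q\le K\eta\}$ is complete.

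\emph{Step 1: linking.} For small $t>0$, depending on $k$, let
\[
\mathcal B=\{(w,\xi)\in\mathcal X:\{x_1,\dots,x_k\}\in\mathcal T,\ A=t\}.
\]
This is a submanifold of codimension $k+N$, closed in $\mathcal X$. On it
$Q-A\le C_kt^{2\gamma/s}$, and $2\gamma/s>1$. By \eqref{E}, we may fix
$t$ so small that $Q<K\eta$ and $\tPhi\ge4\nu$ on $\mathcal B$, for some
$\nu>0$.

Fix $w_0\in\K$. Let $\mathcal A$ be the set of pairs $(w_0,\xi)$ with
aligned centers, a common scale $\eps>\eps_*$, and $Q<K\eta$. It is a
relatively compact open subset of a manifold of dimension $k+N$. On its
boundary, $\eps=\eps_*$ or $Q=K\eta$. By \eqref{E2} and \eqref{wall}, we
can choose $\eps_*<(t/k)^{1/s}$ so that $\tPhi\le\nu$ on
$\partial\mathcal A$. By Lemma~\ref{chain}, $\tPhi\le C\delta_k$ on
$\overline{\mathcal A}$. By Lemma~\ref{torus}, $\mathcal A$ meets
$\mathcal B$ transversally in exactly one point. The mod~2 intersection
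number is a homotopy invariant, so no homotopy in $\mathcal X$ that fixes
$\partial\mathcal A$ can move $\overline{\mathcal A}$ off $\mathcal B$.

\emph{Step 2: a Palais--Smale sequence.} Suppose that
$|\nabla\tPhi|\ge2\kappa>0$ on
$\mathcal X_0\cap\{\nu\le\tPhi\le C\delta_k\}$. Choose a locally
Lipschitz field $X$ on $\mathcal X$ with
$|X-\nabla\tPhi|\le\min\{\kappa,\eta\}$. Choose a smooth $\chi\ge0$ that
vanishes on $(-\infty,\nu]$ and equals $1$ on $[2\nu,\infty)$. Move
$\overline{\mathcal A}$ by the flow of $-\chi(\tPhi)X/(1+|X|)$. Where
$J(w)$ is close to $c_\mu+\eta$, \eqref{der0} and Lemma~\ref{bg}(iii)
give
\[
\ip X{\nabla_\M J}\ge|\nabla_\M J|\,(c\eta^{1-\vartheta}-C\eta)>0 .
\]
So the trajectories cannot cross $J(w)=c_\mu+\eta$. By \eqref{wall} they
cannot cross $Q=K\eta$ either. They remain in $\mathcal X_0$ and exist
for all time. The flow fixes $\partial\mathcal A$ and carries
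$\overline{\mathcal A}$ into $\{\tPhi\le2\nu\}$ in finite time. This
contradicts Step~1. Hence there is a sequence in $\mathcal X_0$ with
$\nu\le\tPhi\le C\delta_k$ and $|\nabla\tPhi|\to0$.

\emph{Step 3: the limit.} Pass to a subsequence along which
$\eps_1\ge\dots\ge\eps_k$ and all parameters converge, with $\eps_i\to0$
exactly for $i>m$. For these indices,
$\partial_{i0}\Phi=\partial_{i0}\tPhi+sH'(A)\eps_i^s\to0$. Applying
\eqref{D2} to $i=k,k-1,\dots,m+1$ in turn, we get $Q_i\to0$ for all
$i>m$. By Lemma~\ref{remove}, the limit is a critical point of $\tPhi$
with $m$ bubbles and with value in $[\nu,C\delta_k]$. If $m=0$, it would
be a critical point of $J|_\M$ with $c_\mu<J(w)\le c_\mu+\eta$.
Lemma~\ref{bg}(iii) excludes this.
\end{proof}

\begin{lemma}\label{inactive}
For large $k$, the critical point of Proposition~\ref{minmax} satisfies
$A\le\eta$.
\end{lemma}

\begin{proof}
At this point $\partial_{i0}\Phi=sH'(A)\eps_i^s\ge0$, so \eqref{D} gives
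\begin{equation}\label{KKT}
(1+\sigma)s\,b_i\eps_i^s\ge(1-\sigma)\gamma\sum_{j\not\prec i}I_{ij}
-(1+\sigma)\gamma\sum_{j\prec i}I_{ij}.
\end{equation}
We claim that
\begin{equation}\label{gap}
\cI\le(1-c)\cS .
\end{equation}
We shall use that $j\prec i$ implies
$q_{ij}\ge c_L(\eps_j/\eps_i)^\gamma$.

\emph{Case 1: $N\le6$.} Here $s=\gamma$; take $\sigma=1/7$. Suppose that
$i\prec j$ for some pair, and choose one with $\eps_i$ minimal. No index
$l$ satisfies $l\prec i$, so \eqref{KKT} gives
$c_La_i/a_j\le q_{ij}\le Ca_i$. This is impossible, as $a_j\le K\eta$.
So the relation $\prec$ is empty. Summing \eqref{KKT} over $i$ gives
$\cI\le\frac23\cS$.

\emph{Case 2: $N\ge7$.} Here $s=2$ and $b_i$ is constant. Fix a small
$\kappa>0$, take $\sigma=\kappa^2$, and introduce the weights
\[
h_i=\frac12+\frac{\pi_i^{-\alpha}-1}\kappa,\qquad
\pi_i=\frac{\eps_i^2}A,\qquad\alpha=\frac{\kappa\gamma}{2|\log\eta|}<1 .
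\]
They satisfy $\frac12\le h_i\le\pi_i^{-\alpha}/\kappa$. If $j\prec i$,
then $q_{ij}\le K\eta$ gives
$\log(\pi_i/\pi_j)\ge\frac2\gamma(|\log\eta|-C_L)$, and therefore
\[
h_j-h_i\ge\pi_i^{-\alpha}\,\frac\alpha\kappa\log\frac{\pi_i}{\pi_j}
\ge\pi_i^{-\alpha}\Big(1-\frac{C_L}{|\log\eta|}\Big).
\]
Multiply \eqref{KKT} by $h_i/\gamma$ and sum over $i$. On the right,
$I_{ii}$ has coefficient at least $(1-\sigma)/2$, and a pair of unrelated
indices has coefficient at least $1-\sigma$. For large $k$, a pair
$j\prec i$ has coefficient
\[
(1-\sigma)(h_j-h_i)-2\sigma h_i\ge1-3\kappa .
\]
By concavity, $\sum_i\pi_i^{1-\alpha}\le k^\alpha$. We obtain
\[
(1-3\kappa)\cI\le(1+\kappa^2)\,\frac2\gamma
\Big(\frac12+\frac{k^\alpha-1}\kappa\Big)\cS .
\]
As $k\to\infty$ we have
$\log k/|\log\eta|\to(N-4)/N=(\gamma-1)/(\gamma+1)$. If we let
$k\to\infty$ and then $\kappa\to0$, the resulting bound for $\cI/\cS$
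tends to
\[
\frac1\gamma+\frac{\gamma-1}{\gamma+1}
=1-\frac{\gamma-1}{\gamma(\gamma+1)}<1 .
\]
This proves \eqref{gap} for a suitable fixed $\kappa$.

By \eqref{gap} and \eqref{E}, $Q\le CA$ and $\Phi\ge cA$. Furthermore,
$sH'(A)A=\sum_i\partial_{i0}\Phi\le CA$. Hence
$H(A)=\frac14\eta^{3/2}H'(A)^2\le C\eta^{3/2}$. If $A>\eta$, then
$\tPhi\ge c\eta-C\eta^{3/2}$. For large $k$ this contradicts
$\tPhi\le C\delta_k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{constr}]
By Lemma~\ref{inactive}, $H(A)=H'(A)=0$ at the critical point of
Proposition~\ref{minmax}. It is therefore a critical point of $\Phi$ with
$0<\Phi\le C\delta_k$. Lemma~\ref{der} and \eqref{loc} finish the proof.
\end{proof}

\subsection{The number of bubbles}

\begin{lemma}\label{poho}
In Theorem~\ref{constr}, $m\to\infty$ as $k\to\infty$. If $\Omega$ is a
ball, $u$ is nonradial for large $k$.
\end{lemma}

\begin{proof}
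Suppose that $m$ is constant along a subsequence. Let $\eps_1$ be the
largest scale. Since $\partial_{i0}\Phi=0$, induction in \eqref{D2} gives
$Q_i\le C_m\eps_i^s$. Put
\[
\ell_i=\eps_i^{1-s/(2\gamma)},\qquad
M=a_1\ell_1^{2-N}=\eps_1^{s-\gamma}\ge1 .
\]
Then $d_i\ge c_m\ell_i$, $\ell_1\to0$, $\eps_1/\ell_1\to0$ and
$M^2\ell_1^{N-2}=\eps_1^s$. We pass to further subsequences freely. Let
$y_0=x_1$ if $d_1/\ell_1\to\infty$. Otherwise let $y_0$ be a boundary
point nearest to $x_1$. We may assume that each $(x_j-y_0)/\ell_1$
converges or tends to infinity.

We have $P_j\asymp U_j$, $a_j\le a_1$, $\|\phi\|_*\to0$ and
$\ell_1^2M^{p-1}=(\eps_1/\ell_1)^2\to0$. By elliptic estimates,
$M^{-1}u(y_0+\ell_1y)$ converges in $C^1_{\rm loc}$, outside a large
ball, to a harmonic function $v$. Its domain is $\R^N$ or a half-space,
minus that ball. In the second case the convergence holds up to the
boundary, $v$ satisfies the Neumann condition, and we reflect it evenly.
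Moreover $v+\lambda\asymp|y|^{2-N}$ at infinity, where
$\lambda=\lim|w(y_0)|/M$. Thus
\[
v=-\lambda+\alpha|y|^{2-N}+O(|y|^{1-N}),\qquad\alpha>0,
\]
with $\lambda>0$ if $N\le6$ and $\lambda=0$ if $N\ge7$. The field
$(y\cdot\nabla v+\gamma v)\nabla v-\frac12|\nabla v|^2y$ is divergence
free. Letting the radius tend to infinity, we find that its flux through
every large sphere is $\gamma(N-2)|\mathbb S^{N-1}|\lambda\alpha$.

Now let $z=y-y_0$ and
$\mathfrak e=\frac12|\nabla u|^2+\frac\mu2u^2-\frac1{p+1}|u|^{p+1}$.
Integrate the Pohozaev identity
\[
\operatorname{div}\big[(z\cdot\nabla u+\gamma u)\nabla u
-\mathfrak e\,z\big]=-\mu u^2
\]
over $\mathcal D=\Omega\cap B(y_0,\varrho\ell_1)$, with $\varrho$ large
and fixed. The spherical part of $\partial\mathcal D$ contributes
$(c'\lambda\alpha+o(1))\eps_1^s$, where $c'>0$. On
$\partial\Omega\cap\partial\mathcal D$ we have $\partial_\nu u=0$ and
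$|z\cdot\nu|\le C\ell_1^2$. From $u=Tf(u)$ and \eqref{G1} we get
$|\mathfrak e|\le C_m(1+\sum_ja_j^2D_j^{2-2N})$. Also
\[
\int_{\partial\Omega}a_j^2D_j^{2-2N}\le\frac{Cq_{jj}}{d_j}
\le\frac{C_m\eps_j^s}{\ell_j}\le\frac{C_m\eps_1^s}{\ell_1},
\]
because $s-1+s/(2\gamma)\ge0$. So this part of the boundary contributes
$O(\ell_1^{N+1}+\ell_1\eps_1^s)=o(\eps_1^s)$. We conclude that
\[
-\mu\int_{\mathcal D}u^2=(c'\lambda\alpha+o(1))\eps_1^s .
\]
This is impossible if $\lambda>0$. It is also impossible if $s=2$, since
$\|u-U_1\|_1\to0$ implies $\int_{\mathcal D}u^2\ge c\eps_1^2$. Hence
$m\to\infty$.

Finally, let $\Omega$ be a ball centered at $0$, and suppose that $u$ is
radial along a subsequence. By \eqref{loc} and \eqref{VW},
$a_iu(x_i+\eps_i\,\cdot)\to U$ in $L^r_{\rm loc}$, uniformly in $i$. Hence
$|x_i|\le C\eps_i$ for all $i$; otherwise $U$ would be invariant under
the translations of a hyperplane. It follows that $q_{1j}\ge ca_j/a_1$,
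so $\sum_{j\ge2}a_j=o(a_1)$. The preceding argument now applies with
$y_0=x_1$ and no bound on $m$. Indeed, the other bubbles do not
contribute to $v$, and $\mathcal D$ does not reach $\partial\Omega$. We
obtain the same contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $u_n$ be the solution of Theorem~\ref{constr} for $k=2^n$, and let
$w_n$ be its background. It is continuous, hence of class
$C^2(\overline\Omega)$ by elliptic regularity. Along a subsequence,
$w_n\to w\in\K$ uniformly. By \eqref{loc} and \eqref{VW},
$\|u_n-w_n\|_{L^1}\le CQ\to0$, so $u_n$ is negative somewhere. Since
$P_i\ge cU_i$ and $\|\phi\|_*\to0$, we have
\[
u_n\ge w_n-o(1)+\frac c2\sum_{i\ge1}U_i .
\]
This gives the lower bound in the theorem and shows that $u_n(x_1)>0$.
The remaining assertions follow from Theorem~\ref{constr} and
Lemma~\ref{poho}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{pos}]
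Let $N\ge5$. We repeat the proof without the background. That is, we
replace $w$ and $c_\mu$ by $0$ and delete the index $0$, so that
$\rho=\sum_{i\ge1}U_i$. We take $s=2$,
$b_i=\frac\mu2\int U^2$ and $\delta_k=k^{-N/(N-4)}$.

The inequality $s\le\gamma$, which now fails for $N=5$, was used only to
bound terms involving the background, through $a_i\le Q_i$ and $M\ge1$.
Those terms are absent. Lemma~\ref{one} holds with $s=2$ for all
$N\ge5$, as its proof shows. We still have $2\gamma>s$, so
Section~\ref{red}, Appendix~\ref{appB}, Lemma~\ref{chain} and
Proposition~\ref{minmax} apply. The case $m=0$ is excluded there because
it gives $\tPhi=0$. In Lemma~\ref{inactive} we use Case~2, which requires
only $s=2$, a constant $b_i$ and $\gamma>1$. In Lemma~\ref{poho} we have
$\lambda=0$ and $s=2$. We obtain solutions $u=\sum_{i=1}^mP_i+\phi$ with
$m\to\infty$ and $J(u)-m\beta\to0$. They are positive because
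$u\ge(c-o(1))\rho$.
\end{proof}

\appendix

\section{Estimate of Approximate Solution}\label{appA}

Let $\Gamma$ and $Y$ be the decaying fundamental solutions of $-\Delta$
and $-\Delta+\mu$ in $\R^N$. Let $G$ be the kernel of $T$, and write
$G(x,y)=Y(x-y)+R(x,y)$. We use the standard bounds
\begin{equation}\label{G1}
G(x,y)\asymp|x-y|^{2-N},\qquad|\nabla G(x,y)|\le C|x-y|^{1-N}
\qquad(x,y\in\overline\Omega),
\end{equation}
which are obtained by local reflection across the boundary; compare
\cite{DRW}. Let $d(x)=\operatorname{dist}(x,\partial\Omega)$. The
function $R$ is symmetric and solves the homogeneous equation in each
variable. The maximum principle and interior estimates give
\begin{equation}\label{G2}
|R(x,y)|\le Cd(x)^{2-N},\qquad
|\nabla R(x,y)|\le Cd(x)^{1-N},
\end{equation}
the first for all $y\in\Omega$ and the second for $|x-y|\le d(x)/2$.
When $d(x)\to0$ and we rescale by $d(x)$, the kernel $G$ converges to the
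Neumann function of a half-space, by \eqref{G1} and Liouville's theorem.
So $d(x)^{N-2}R(x,x)\to\Gamma(2e_1)>0$, and there is $C_0$ with
\begin{equation}\label{G3}
R(x,x)+C_0\asymp d(x)^{2-N}\qquad(x\in\Omega).
\end{equation}

Let $y\mapsto\hat y\in\mathbb S^N$ be the inverse stereographic
projection of $(y-x_i)/\eps_i$. Up to constant factors, $U_i^{p+1}dy$ is
the round measure, and $\Gamma(x-y)/(U_i(x)U_i(y))$ equals
$|\hat x-\hat y|^{2-N}$. In particular $\|\phi\|_i$ is, up to a constant,
the norm of $\phi/U_i$ in $L^r(\mathbb S^N)$. Since $r<N/(N-2)$,
Minkowski's inequality gives
\begin{equation}\label{S1}
\|\Gamma*g\|_i\le C\int_{\R^N}|g|U_i .
\end{equation}
The integral $\int U_j^pU_i$ is symmetric in $i$ and $j$. Suppose that
$\eps_j\le\eps_i$. The integral is at most $Ba_jU_i(x_j)$, because $U_i$
is superharmonic, and the ball $B(x_j,\eps_j)$ contributes a fixed
fraction of this. Hence, for $i\ne j$,
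\begin{equation}\label{S2}
\int_{\R^N}U_j^pU_i\asymp q_{ij},\qquad\|U_j\|_i\le Cq_{ij},\qquad
\|\rho_i\|_i\le CQ_i .
\end{equation}
A direct integration also gives, for $0<\tau\le1/2$,
\begin{equation}\label{S3}
\Gamma*\big(U_i^p\one_{\{|y-x_i|\ge\eps_i/\tau\}}\big)\le C\tau^2U_i .
\end{equation}

The next lemma is what makes the reduction uniform in $k$.

\begin{lemma}\label{many}
For $0<\tau\le1/2$, let
$\omega_j=\{\rho_j\le\tau U_j\}\cap B(x_j,\eps_j/\tau)$ and
$\omega_*=\R^N\setminus\bigcup_j\omega_j$. Then
\[
\Gamma*(\rho^p\one_{\omega_*})
\le C\big(\tau^2+(Q/\tau)^{2/(N-2)}\big)\rho\qquad\text{in }\R^N .
\]
The same holds for every subfamily of $U_0,\dots,U_k$. Consequently,
\begin{equation}\label{S4}
\Gamma*\rho^p\le C\rho,\qquad\int_{\R^N}\rho_i^pU_i\le CQ_i .
\end{equation}
\end{lemma}

\begin{proof}
Let $\omega'$ be the set where $\rho_j>\tau U_j$ for all $j$. On
$\omega_*\setminus\omega'$ we have
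$\rho^p\le C\sum_jU_j^p\one_{\{|y-x_j|\ge\eps_j/\tau\}}$, and \eqref{S3}
handles this part.

Since $\eps_i^2+\eps_j^2+|x_i-x_j|^2\le4\max\{D_i,D_j\}^2$, we have
$U_iU_j\le Cq_{ij}(D_i^{2-N}+D_j^{2-N})$. Therefore, on $\omega'$,
\[
\frac\tau2\rho^2\le\sum_jU_j\rho_j
\le C\sum_{i\ne j}q_{ij}|y-x_i|^{2-N}.
\]
Also $\rho\le C\sum_ja_j|y-x_j|^{2-N}$. Put $a=\sum_ja_j$ and
$q=\sum_{i\ne j}q_{ij}\le CQ$. The weak type estimate for Newtonian
potentials of measures gives
\[
|\omega'\cap\{\rho>t\}|
\le C\min\Big\{\frac at,\frac q{\tau t^2}\Big\}^{N/(N-2)} .
\]
Multiply by $t^{p-1}$ and integrate, splitting at $t=q/(\tau a)$. The
result is
\begin{equation}\label{mass}
\int_{\omega'}\rho^p\le C(q/\tau)^{2/(N-2)}\sum_ja_j ,
\end{equation}
and this holds for any finite family of bubbles in $\R^N$.

Fix $x\in\R^N$ and apply the Kelvin transform with center $x$. It sends
$U_j$ to a bubble whose parameter $a_j$ is a constant multiple of
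$U_j(x)$. It preserves the ratios $U_i/U_j$. It also preserves $q_{ij}$,
since $q_{ij}^{-1/\gamma}$ is twice the hyperbolic cosine of the
hyperbolic distance between $(x_i,\eps_i)$ and $(x_j,\eps_j)$. For the
transformed family, \eqref{mass} reads
\[
\int_{\omega'}|x-y|^{2-N}\rho(y)^p\,dy\le C(q/\tau)^{2/(N-2)}\rho(x).
\]
This proves the main estimate. Taking $\tau=1/2$ and using
$\rho^p\le CU_j^p$ on $\omega_j$, we get $\Gamma*\rho^p\le C\rho$.
Applying this to the family without $U_i$ gives
$\int\rho_i^pU_i=\int U_i^p\,\Gamma*\rho_i^p\le C\int U_i^p\rho_i\le CQ_i$.
\end{proof}

From now on $\tau=Q^{1/N}$. Then the factor in Lemma~\ref{many} is
$o(1)$, and $\eps_i/(\tau d_i)=o(1)$ for $i\ge1$. Put
$b_\infty=\frac\mu2\int U^2$ if $N\ge5$, and $b_\infty=0$ if $N=3,4$.

\begin{lemma}\label{one}
Let $i\ge1$.
\begin{enumerate}
\item $P_i\asymp U_i$ and $|\hZ_{il}|\le CU_i$ in $\Omega$, and
$|P_i-U_i|+|\hZ_{il}-Z_{il}|=o(1)U_i$ in $B(x_i,\eps_i/\tau)$.
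\item $\hZ_{i0}=\gamma(1-2\eps_i^2/D_i^2)P_i+o(1)U_i$ in $\Omega$.
\item $\|\one_\Omega(P_i-U_i)\|_i\le CQ_i$.
\item $\int_\Omega U_i^p\hZ_{i0}
=\gamma B^2a_i^2R(x_i,x_i)-2b_\infty\eps_i^2+o(Q_i)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first bounds in (i) follow from \eqref{G1} and $|Z_{il}|\le CU_i$. By
\eqref{G2}, $G(x,y)=(1+o(1))\Gamma(x-y)$ for
$x,y\in B(x_i,\eps_i/\tau)$. Together with \eqref{S3}, this gives the
rest of (i).

We have $Z_{i0}=\gamma(1-2\eps_i^2/D_i^2)U_i$, so (ii) holds in
$B(x_i,\eps_i/\tau)$. For $y$ outside this ball and
$|x-x_i|\le\eps_i/\sqrt\tau$, \eqref{G1} gives
$G(y,x)=(1+o(1))G(y,x_i)$. Using \eqref{S3} again,
\[
P_i(y)=Ba_iG(y,x_i)+o(1)U_i(y),\qquad
\hZ_{i0}(y)=\gamma Ba_iG(y,x_i)+o(1)U_i(y).
\]
This proves (ii).

Let $B_i=B(x_i,d_i/4)$. Since $Y*U_i^p=U_i-\mu Y*U_i$, we have in
$\Omega$
\begin{equation}\label{dec}
P_i=U_i-\mu Y*U_i+\int_{B_i}R(x,\cdot)U_i^p(x)\,dx
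+O\big(\Gamma*(U_i^p\one_{\R^N\setminus B_i})\big).
\end{equation}
By \eqref{S1}, the last term has $\|\cdot\|_i$ norm
$O((\eps_i/d_i)^N)=o(q_{ii})$. The third term is bounded by
$Ca_id_i^{2-N}$, and $\|\one_\Omega\|_i\le Ca_i$, so its norm is
$O(q_{ii})$. For the second term, $Y*U_i=\Gamma*(Y*U_i^p)$ gives
\[
\|Y*U_i\|_i\le C\int U_i\,(Y*U_i^p)=C\int U_i^p\,(Y*U_i).
\]
If $N\ge5$, this is at most $C\int U_i^2=C\eps_i^2$. If $N=3,4$, it is at
most $Ca_i\|Y\|_{L^{7/5}}\|U_i\|_{L^{7/2}}=o(a_i)$. This proves (iii).

For (iv), write
$\int_\Omega U_i^p\hZ_{i0}=\int_\Omega pU_i^{p-1}Z_{i0}P_i$ and insert
\eqref{dec}. Since $\int_{\R^N}U_i^pZ_{i0}=0$, the first and last terms
contribute $O((\eps_i/d_i)^N)$. By \eqref{G2} and
$\int pU_i^{p-1}Z_{i0}=\gamma Ba_i$, the third contributes
$\gamma B^2a_i^2R(x_i,x_i)+o(q_{ii})$. The second contributes $o(a_i)$ if
$N=3,4$. If $N\ge5$, scaling and dominated convergence give
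\[
\int_\Omega pU_i^{p-1}Z_{i0}\,(Y*U_i)
=\int_{\R^N}Z_{i0}U_i+o(\eps_i^2)
=\eps_i^2\int_{\R^N}U^2+o(\eps_i^2).\qedhere
\]
\end{proof}

By Lemma~\ref{one} and \eqref{S2},
\begin{equation}\label{VW}
\|\one_\Omega(V-W_i)\|_i\le CQ_i\qquad(0\le i\le k).
\end{equation}

\begin{proposition}\label{err}
The error $\mathcal E=f(V)-\sum_{j=0}^kf(W_j)$ satisfies
$\Gamma*(|\mathcal E|\one_\Omega)\le o(1)\rho$ in $\R^N$.
\end{proposition}

\begin{proof}
On $\omega_j\cap\Omega$ we have $V=W_j+o(1)U_j$ by Lemma~\ref{one}(i),
and $\sum_{l\ne j}U_l^p\le\tau^pU_j^p$. So $|\mathcal E|\le o(1)U_j^p$
there. On $\omega_*\cap\Omega$ we have $|\mathcal E|\le C\rho^p$, and
Lemma~\ref{many} applies.
\end{proof}

\section{Energy Expansion}\label{appB}

For $1\le i,j\le k$ define
\[
I_{ij}=\ip{P_i}{P_j}\quad(i\ne j),\qquad
I_{ii}=B^2a_i^2\big(R(x_i,x_i)+C_0\big),
\]
and
\[
b_i=B|w(x_i)|\quad(N\le5),\qquad
b_i=B|w(x_i)|+b_\infty\quad(N=6),\qquad
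b_i=b_\infty\quad(N\ge7).
\]
Then $b_i\asymp1$. Also $I_{ij}\asymp q_{ij}$, by Lemma~\ref{one}(i),
\eqref{S2} and \eqref{G3}. Let $\cS$ and $\cI$ be as in \eqref{E}. The
point of the next estimate is that its error is measured by $Q_i$, not by
$Q$.

\begin{proposition}\label{grad}
For $1\le i\le k$ we have
$\partial_{i0}\Phi=\partial_{i0}(\cS-\cI)+o(Q_i)$.
\end{proposition}

\begin{proof}
We use the notation \eqref{Ri}. By \eqref{loc} and \eqref{VW},
$\|v_i\|_i\le CQ_i$. We first show that
\begin{equation}\label{Rg}
\int_\Omega|\cR_i-g_i|\,U_i=o(Q_i).
\end{equation}
Fix $t\in(0,1)$. On $\{U_i\ge t\rho_i\}$ the ratio $v_i/U_i$ is bounded
by $C_t$, so
\[
|\cR_i|+|g_i|\le C_tU_i^p\big(|v_i/U_i|^r+(\rho_i/U_i)^r\big).
\]
This region contributes at most $C_tQ_i^r$. Let $V'=V-P_i$. On
$\{U_i<t\rho_i\}$ we have $|u-V'|\le(Ct+o(1))\rho_i$, so
\[
|\cR_i-f(V')|\le C(t+t^{p-1}+o(1))\rho_i^p .
\]
By \eqref{S4}, this term contributes $C(t+t^{p-1}+o(1))Q_i$. Finally,
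Proposition~\ref{err} for the configuration without the $i$th bubble
gives
\[
\int_\Omega|f(V')-g_i|U_i
=\int_{\R^N}U_i^p\;\Gamma*\big(|f(V')-g_i|\one_\Omega\big)
\le o(1)\int_{\R^N}U_i^p\rho_i=o(Q_i).
\]
Since $t$ is arbitrary, \eqref{Rg} follows.

Now $u=U_i+v_i$ and $f(u)=U_i^p+pU_i^{p-1}v_i+\cR_i$. With all integrals
taken over $\Omega$,
\[
\ip{\nabla J(u)}{\hZ_{i0}}
=p\int U_i^pZ_{i0}+p\int U_i^{p-1}v_i(Z_{i0}-\hZ_{i0})
-\int U_i^p\hZ_{i0}-\int\cR_i\hZ_{i0}.
\]
The first term is $O((\eps_i/d_i)^N)$. The second is $o(1)\|v_i\|_i$, by
H\"older's inequality and Lemma~\ref{one}(i). By \eqref{der0} and
\eqref{Rg},
\[
\partial_{i0}\Phi=-\int U_i^p\hZ_{i0}-\int f(w)\hZ_{i0}
-\sum_{j\ge1,\,j\ne i}\partial_{i0}I_{ij}+o(Q_i).
\]
The functions $Tf(w)=w+o(1)$ are equicontinuous, so
\[
-\int f(w)\hZ_{i0}=-\int pU_i^{p-1}Z_{i0}\,Tf(w)
=\gamma Ba_i|w(x_i)|+o(a_i).
\]
Combine this with Lemma~\ref{one}(iv) and
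$\frac12\partial_{i0}I_{ii}=\gamma I_{ii}$. The terms not recorded in
$\cS-\cI$ are $C_0a_i^2$, and whichever of $a_i$ and $\eps_i^2$ is of
higher order than $\eps_i^s$. They are all $o(Q_i)$.
\end{proof}

\begin{proposition}
The estimates \eqref{E} and \eqref{D} hold, and
$|\partial_{i0}\Phi|\le CQ_i$.
\end{proposition}

\begin{proof}
Label the bubbles so that $\eps_k$ is the smallest scale, and replace
$\eps_k$ by $\lambda\eps_k$ with $0<\lambda\le1$. This does not increase
$Q$, and it replaces $Q_k$ by at most $C\lambda^{1/2}Q_k$. Integrate
Proposition~\ref{grad} against $d\lambda/\lambda$, using
Lemma~\ref{remove} at $\lambda=0$. We find that deleting the $k$th bubble
changes $\Phi-\cS+\cI$ by $o(Q_k)$. Deleting all the bubbles in this way
proves \eqref{E}.

For $j\ne i$, Lemma~\ref{one}(ii) gives
\[
\partial_{i0}I_{ij}=\int_\Omega U_j^p\hZ_{i0}
=\gamma I_{ij}-2\gamma\int_\Omega U_j^pP_i\frac{\eps_i^2}{D_i^2}
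+o(q_{ij}).
\]
Hence $|\partial_{i0}I_{ij}|\le(\gamma+o(1))I_{ij}$, and so
$|\partial_{i0}\Phi|\le CQ_i$. Suppose now that $j\not\prec i$. On
$B(x_i,L\eps_i)$ we then have
$D_j^2\ge c_L(\eps_i^2+\eps_j^2+|x_i-x_j|^2)$, that is,
$U_j\le C_Lq_{ij}/a_i$. This ball contributes at most $C_Lq_{ij}^p$ to
the last integral. Outside it, $\eps_i^2/D_i^2\le L^{-2}$. Thus, for
fixed $L$,
\[
\partial_{i0}I_{ij}\ge\gamma\big(1-2L^{-2}-o(1)\big)I_{ij}
\qquad(j\not\prec i,\ j\ne i).
\]
Choose $L$ with $2L^{-2}<\sigma/2$. Since
$Q_i\asymp b_i\eps_i^s+\sum_jI_{ij}$, the error in
Proposition~\ref{grad} can be absorbed, and \eqref{D} follows.
\end{proof}

\end{document}
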